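\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=24mm]{geometry}
\usepackage{hyperref}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prp}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{problem}[thm]{Problem}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\TC}{\operatorname{TC}}
\newcommand{\cd}{\operatorname{cd}}
\newcommand{\Conf}{\operatorname{Conf}}
\newcommand{\UConf}{\operatorname{UConf}}
\newcommand{\conj}{\operatorname{conj}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\sing}{\mathrm{sing}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}

\begin{document}
\title{Topological complexity of braid groups}
\author{Claude}
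\date{Autonomous unpublished manuscript}
\subjclass[2020]{55M30 (primary), 20F36, 55R70, 55R80 (secondary)}
\begin{abstract}
We prove that the space of unordered configurations of $n\ge2$ points in the plane has topological complexity $2n-3$, as conjectured by Bianchi and Recio-Mitter.
More generally, we determine all the sequential topological complexities of the Artin groups of finite type and of irreducible affine type, of the braid groups of complex reflection groups, and of the braid groups of closed aspherical surfaces other than the Klein bottle.
The lower bounds come from the fiberwise projective spaces of the conjugation bundle, with coefficients chosen to make centralizers acyclic.
The same method shows that $\TC(G)\ge a+k$ for every countable group $G$ which contains $\ZZ^a$ and has nonzero $k$-th $\ell^2$-Betti number.
\end{abstract}
\maketitle

\section{Introduction}
\label{section_intro}

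Topological complexity measures how many continuous rules are needed to plan motions in a space.
It was introduced by Farber \cite{Far03}, and its sequential version by Rudyak \cite{Rud10}.

\begin{dfn}
The \textit{sectional category} of a map $Y\to X$ is the least $k$ such that $X$ is covered by $k+1$ open sets, over each of which the map has a homotopy section.
For $r\ge2$, the \textit{$r$-th topological complexity} $\TC_r(X)$ of a path-connected space $X$ is the sectional category of the diagonal $X\to X^r$.
We write $\TC=\TC_2$, and $\TC_r(G)=\TC_r(BG)$ for a discrete group $G$.
\end{dfn}

The basic examples are the space $\Conf_n(S)$ of ordered $n$-tuples of distinct points in a surface $S$ and its quotient $\UConf_n(S)$ by the symmetric group.
They model the collision-free motion of $n$ labeled and of $n$ identical robots, respectively.
If $S$ is aspherical, they are classifying spaces of the pure braid group and the braid group of $S$ \cite{FN62}.

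The ordered case is well understood for orientable surfaces.
Farber and Yuzvinsky \cite{FY04} proved $\TC(\Conf_n(\CC))=2n-3$, Yuzvinsky \cite{Yuz16} extended this to reflection arrangements, and Cohen and Farber \cite{CF11} treated closed orientable surfaces.
Their lower bounds are long cup products of classes of degree one.
Such products are not available for $\UConf_n(\CC)$, which has the rational cohomology of a circle.

Progress on the unordered case has rested on a theorem of Grant, Lupton and Oprea \cite{GLO15}: if every conjugate of a subgroup $A\subset G$ meets a subgroup $\Gamma\subset G$ trivially, then $\TC(G)\ge\cd(A\times\Gamma)$.
Grant and Recio-Mitter \cite{GR18} applied it to groups lying between the pure and the full braid groups.
Bianchi and Recio-Mitter \cite{BR19} used it to compute $\TC(\UConf_n(S))$ for almost all punctured surfaces.
For the plane and for a closed aspherical surface $\Sigma$, they obtained
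\[
2n-O(\sqrt n)\le\TC(\UConf_n(\CC))\le2n-2
\quad\text{and}\quad
2n\le\TC(\UConf_n(\Sigma))\le2n+2,
\]
and they conjectured that the value for the plane is $2n-3$.
As far as we know, these have remained the best general bounds.

Our main goal is to prove this conjecture and to close the gap for closed surfaces.
For all $n\ge2$ and $r\ge2$, we show
\[
\TC_r(\UConf_n(S))=
\begin{cases}
r(n-1)-1 & \text{if $S$ is the plane (Corollary \ref{cor_plane})},\\
r(n+1)-2 & \text{if $S$ is the torus (Theorem \ref{thm_torus})},\\
r(n+1) & \text{if $S$ is closed and $\chi(S)<0$ (Theorem \ref{thm_hyperbolic})}.
\end{cases}
\]
The last case includes non-orientable surfaces.
We do not determine the value for the Klein bottle.
The first case is an instance of a formula for aspherical hyperplane arrangements and their quotients by reflection groups (Theorem \ref{thm_arrangement}), which covers every Artin group of finite type.
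We also obtain a lower bound for arbitrary countable groups in terms of $\ell^2$-Betti numbers (Theorem \ref{thm_l2}).
It is sharp for irreducible affine Artin groups and for torsion-free subgroups of finite index in $\Out(F_n)$ (Corollary \ref{cor_l2}).

The spaces used for the lower bounds appear in Tsutaya's work on higher homotopy normality \cite{Tsu21}.
There the conjugation action of $G$ is encoded in the fiberwise projective spaces
\[
EG\times_GB_kG\subset EG\times_GBG\cong BG\times BG
\]
of the group bundle $EG\times_{\conj}G$, and a factorization through a fiberwise projective space is ruled out by computing its cohomology.
These spaces also govern topological complexity, as shown by Iwase and Sakai \cite{IS10}.
For a discrete group, their cohomology is assembled from that of centralizers.
This is the source of the obstructions of Farber and Mescher \cite{FM20}; see also \cite{FGLO19}.
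Braid groups have very large centralizers, so these obstructions do not vanish for dimensional reasons.
Our new step is to restrict the conjugation action to an abelian subgroup and to choose coefficients for which all its nontrivial centralizers are acyclic.
For the plane, a generic local system of rank one does this.
The upper bounds extend an estimate of Grant \cite{Gra12} for free actions to torus actions with finite stabilizers.

Section \ref{section_projective} describes the fiberwise projective spaces and derives a cohomological criterion from them.
Section \ref{section_acyclic} contains the general lower bounds, and Section \ref{section_torus} the upper bound.
They are applied to the plane and to arrangements in Section \ref{section_plane}, and to closed surfaces in Section \ref{section_closed}.

Throughout, $r\ge2$, and modules over a group are complex vector spaces with a linear action.
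We use the standard facts that $\TC_r$ is a homotopy invariant and that $\TC_r(X)\le r\dim X$ for a connected CW complex $X$.

\section{Fiberwise projective spaces}
\label{section_projective}

Let $G$ be a discrete group.
The group $G^r$ acts on the set $\Omega=G^{r-1}$ by
\[
(g_1,\ldots,g_r)\cdot(x_2,\ldots,x_r)=(g_2x_2g_1^{-1},\ldots,g_rx_rg_1^{-1}).
\]
The action is transitive, and the stabilizer of $(1,\ldots,1)$ is the diagonal subgroup.
Let $E$ be the geometric realization of the simplicial set whose set of $j$-simplices is $\Omega^{j+1}$, with faces and degeneracies given by omission and repetition.
It is a contractible $G^r$-CW complex.
The fixed set of a subgroup $H\subset G^r$ is obtained by the same construction from $\Omega^H$, so it is empty or contractible.
Let $E_k$ denote the $k$-skeleton of $E$.

\begin{dfn}
The \textit{fiberwise $k$-th projective space} is the Borel construction
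\[
\mathscr{B}_k=EG^r\times_{G^r}E_k,
\]
regarded as a bundle over $BG^r$ with fiber $E_k$.
\end{dfn}

To explain the name, note that the normal subgroup $1\times G^{r-1}$ acts freely on $E_k$.
The quotient is the projective space $B_k(G^{r-1})$, on which the remaining copy of $G$ acts by conjugation.
Hence
\[
\mathscr{B}_k\simeq EG\times_GB_k(G^{r-1}).
\]
For $r=2$, this is the fiberwise projective space of $EG\times_{\conj}G$ used in \cite[Section 9]{Tsu21}.

Let $D\subset G^r$ be a subgroup and $\sigma=(x^0,\ldots,x^j)$ a cell of $E$.
Put
\[
S_\sigma=\{(x^0_i)^{-1}x^l_i\mid2\le i\le r,\ 0\le l\le j\}\subset G.
\]
Then the stabilizer of $\sigma$ in $D$ is
\begin{equation}
\label{eq_stabilizer}
D_\sigma=D\cap\{(g,\,x^0_2g(x^0_2)^{-1},\ldots,x^0_rg(x^0_r)^{-1})\mid\text{$g\in G$ centralizes $S_\sigma$}\}.
\end{equation}
In particular, the first projection is injective on $D_\sigma$.

For a $D$-module $M$ and a $D$-CW pair $(Y,Y')$, we write $H^\ast_D(Y,Y';M)$ for the cohomology of the Borel construction with local coefficients $M$.
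Thus $H^\ast_D(E;M)=H^\ast(D;M)$.
The skeletal filtration gives a first quadrant spectral sequence with first page
\begin{equation}
\label{eq_ss}
\prod_{\sigma}H^t(D_\sigma;M)\Longrightarrow H^{j+t}_D(Y,Y';M),
\end{equation}
where $\sigma$ runs over representatives of the orbits of $j$-cells of $Y$ not in $Y'$.

The next lemma is a form of the classical argument of Schwarz \cite{Sch66}; compare \cite{IS10,FGLO19}.

\begin{lem}
\label{lem_section}
If $\TC_r(G)\le k$, then $H^\ast(D;M)\to H^\ast_D(E_k;M)$ is injective for every subgroup $D\subset G^r$ and every $D$-module $M$.
\end{lem}

\begin{proof}
The diagonal of $BG$ is equivalent to the covering $EG^r\times_{G^r}\Omega\to BG^r$.
Take sections $s_0,\ldots,s_k$ of this covering over open sets $U_0,\ldots,U_k$ covering $BG^r$, and a partition of unity $t_0,\ldots,t_k$ with the support of $t_i$ contained in $U_i$.
Send $b\in BG^r$ to the point with barycentric coordinates $(t_i(b))_i$ in the simplex $(s_i(b))_i$, omitting the indices with $t_i(b)=0$.
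This is a section of $\mathscr{B}_k\to BG^r$.
It pulls back to a section of $ED\times_DE_k\to BD$, and the lemma follows.
\end{proof}

Given $D$, let $E^{\sing}\subset E$ be the subcomplex formed by the cells $\sigma$ with $D_\sigma\ne1$.

\begin{thm}
\label{thm_criterion}
Let $D\subset G^r$ be a subgroup and $M$ a $D$-module.
If
\[
H^m(D;M)\ne0
\quad\text{and}\quad
H^m_D(E^{\sing};M)=0,
\]
then $\TC_r(G)\ge m$.
\end{thm}

\begin{proof}
We may assume $m\ge1$.
A nonzero class $u\in H^m_D(E;M)$ lifts to $H^m_D(E,E^{\sing};M)$.
So its restriction to $E_{m-1}$ comes from $H^m_D(E_{m-1},E_{m-1}\cap E^{\sing};M)$.
This group vanishes by (\ref{eq_ss}), since the cells involved have trivial stabilizers and dimension less than $m$.
Thus $u$ restricts to zero on $E_{m-1}$, and Lemma \ref{lem_section} excludes $\TC_r(G)\le m-1$.
\end{proof}

\section{Acyclic coefficients}
\label{section_acyclic}

We say that a group $H$ is \textit{$M$-acyclic} if $H^t(H;M)=0$ for all $t\ge0$.
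By (\ref{eq_ss}), we have $H^\ast_D(Y;M)=0$ whenever all the cell stabilizers of $Y$ are $M$-acyclic.
We will recognize acyclic groups by the following well-known observation.

\begin{lem}
\label{lem_center}
If $H$ has a central element $z$ such that $z-1$ acts bijectively on $M$, then $H$ is $M$-acyclic.
\end{lem}

\begin{proof}
Multiplication by $z$ is an endomorphism of the $H$-module $M$, and it induces the identity on $H^\ast(H;M)$.
So the map induced by $z-1$ is both zero and bijective.
\end{proof}

\begin{thm}
\label{thm_lower}
Let $A\subset G$ be a free abelian subgroup of finite rank $a$, let $\Gamma\subset G^{r-1}$ be a subgroup, and let $M$ be a $\Gamma$-module.
Suppose the following conditions hold:
\begin{enumerate}
\item
$\gamma-1$ acts bijectively on $M$ for every $\gamma\in\Gamma$ of the form
\[
\gamma=(x_2gx_2^{-1},\ldots,x_rgx_r^{-1})
\quad\text{with $g\in A\setminus\{1\}$ and $x_2,\ldots,x_r\in G$},
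\]
\item
$H^k(\Gamma;M)\ne0$.
\end{enumerate}
Then $\TC_r(G)\ge a+k$.
\end{thm}

\begin{proof}
Let $D=A\times\Gamma$ act on $M$ through $\Gamma$.
By the K\"unneth formula, $H^{a+k}(D;M)$ contains $H^a(A;\CC)\otimes H^k(\Gamma;M)$, which is nonzero.
By (\ref{eq_stabilizer}), each stabilizer $D_\sigma$ embeds in $A$ and hence is abelian.
Any nontrivial element of $D_\sigma$ acts on $M$ through an element $\gamma$ as in (1).
So every nontrivial stabilizer is $M$-acyclic by Lemma \ref{lem_center}.
Therefore $H^\ast_D(E^{\sing};M)=0$, and Theorem \ref{thm_criterion} applies.
\end{proof}

\begin{rem}
For $r=2$, the hypothesis of \cite{GLO15} says that there is no element $\gamma$ as in (1).
In our applications, $\Gamma$ will instead contain every conjugate of $A$.
\end{rem}

Modules satisfying (1) are supplied by $\ell^2$-theory.
For a countable group $\Gamma$, let $\mathcal{U}\Gamma$ be the algebra of operators affiliated to its von Neumann algebra.
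We use the following facts from \cite[Chapters 6 and 8]{Luc02}.
Every non-zero-divisor of the von Neumann algebra is invertible in $\mathcal{U}\Gamma$.
This applies to $\gamma-1$ when $\gamma$ has infinite order, because such a $\gamma$ fixes no nonzero vector of $\ell^2\Gamma$.
Also, for a subgroup $K\subset\Gamma$, the dimension of $H_j(K;\mathcal{U}\Gamma)$ over $\mathcal{U}\Gamma$ is the $\ell^2$-Betti number $b^{(2)}_j(K)$.
Finally, $\ell^2$-Betti numbers satisfy the K\"unneth formula.

Consider the algebraic dual
\[
M_\Gamma=\Hom_\CC(\mathcal{U}\Gamma,\CC).
\]
Since $H^j(K;M_\Gamma)$ is the dual of $H_j(K;\mathcal{U}\Gamma)$, we obtain the following.

\begin{lem}
\label{lem_l2}
If $\gamma\in\Gamma$ has infinite order, then $\gamma-1$ acts bijectively on $M_\Gamma$.
If $K\subset\Gamma$ and $b^{(2)}_j(K)\ne0$, then $H^j(K;M_\Gamma)\ne0$.
\end{lem}

\begin{thm}
\label{thm_l2}
Let $G$ be a countable group containing $\ZZ^a$.
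If $b^{(2)}_k(G)\ne0$, then
\[
\TC_r(G)\ge a+(r-1)k.
\]
\end{thm}

\begin{proof}
The group $\Gamma=G^{r-1}$ has a nonzero $\ell^2$-Betti number in degree $(r-1)k$.
By Lemma \ref{lem_l2}, we can apply Theorem \ref{thm_lower} to the module $M_\Gamma$.
\end{proof}

\begin{cor}
\label{cor_l2}
\begin{enumerate}
\item
If $G$ is an Artin group of irreducible affine type with $d+1$ standard generators, then $\TC_r(G)=rd$.
\item
If $G$ is a torsion-free subgroup of finite index in $\Out(F_n)$ with $n\ge2$, then $\TC_r(G)=r(2n-3)$.
\end{enumerate}
\end{cor}

\begin{proof}
Put $d=2n-3$ in the second case.
It suffices to check that $G$ has a $d$-dimensional classifying space, contains $\ZZ^d$, and has $b^{(2)}_d(G)\ne0$.

In the first case, the Salvetti complex has dimension $d$ and is aspherical by Paolini and Salvetti \cite{PS21}.
By Davis and Leary \cite{DL03}, $b^{(2)}_j(G)$ is then the reduced $(j-1)$-st Betti number of the nerve of the Coxeter system.
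The nerve is the boundary of a $d$-simplex, so $b^{(2)}_d(G)=1$.
Any $d$ of the standard generators span an Artin group of finite type and rank $d$ \cite{vdL83}, and such a group contains $\ZZ^d$ (see Lemma \ref{lem_retract} below).

In the second case, the spine of outer space is contractible of dimension $d$, and $\Out(F_n)$ acts on it with finite stabilizers and contains $\ZZ^d$ \cite{CV86}.
Gaboriau and No\^us \cite{GN21} proved $b^{(2)}_d(\Out(F_n))\ne0$.
The required properties of $G$ follow since it is torsion-free and of finite index.
\end{proof}

\section{Torus actions}
\label{section_torus}

Rotation of the plane acts on $\UConf_n(\CC)$, but not freely.
We show that such an action still lowers the dimensional bound, provided that its fixed sets are connected.
The proof is by equivariant obstruction theory, which is used in a similar way in \cite{Gra19}.

In this section, the dimension of an equivariant CW complex means its topological dimension.
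So a cell $T/F\times D^j$ has dimension $\dim(T/F)+j$.

\begin{prp}
\label{prp_upper}
Let a compact torus $T$ of dimension $c$ act with finite stabilizers on a connected aspherical manifold $X$.
Suppose the following conditions hold:
\begin{enumerate}
\item
$X$ is $T$-homotopy equivalent to a finite $T$-CW complex of dimension at most $d$,
\item
$X^F$ is empty or path-connected for every finite subgroup $F\subset T$.
\end{enumerate}
Then $\TC_r(X)\le rd-c$.
\end{prp}

\begin{proof}
Put $k=rd-c$.
A product of $r$ orbits is a compact smooth manifold with the diagonal $T$-action, so it is a finite $T$-CW complex \cite{Ill83}.
Hence (1) gives a $T$-homotopy equivalence $Z\to X^r$ from a finite $T$-CW complex of dimension at most $rd$.
Its cells have the form $T/F\times D^j$ with $F$ finite and $j\le k$.

Consider the covering of $X^r$ whose fiber over $(y_1,\ldots,y_r)$ consists of the tuples of homotopy classes of paths from $y_1$ to $y_2,\ldots,y_r$.
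It carries an action of $T$, and it is equivalent to the diagonal of $X$ because $X$ is aspherical.
Pull it back to $Z$, and let $J\to Z$ be the fiberwise join of $k+1$ copies of the pullback.
By Schwarz's theorem \cite{Sch66}, a section of $J$ implies $\TC_r(X)\le k$.

We construct an equivariant section cell by cell.
A cell is given by a map $D^j\to Z^F$.
Over $D^j$, the covering is a product $D^j\times\Omega$, and $F$ acts through an action on the set $\Omega$.
The equivariant sections of $J$ over $T/F\times D^j$ correspond to the maps from $D^j$ to the $(k+1)$-fold join
\[
\Omega^F\ast\cdots\ast\Omega^F.
\]
A point of $D^j$ determines $r$ points of $X^F$.
By (2), they can be joined by paths in $X^F$, so $\Omega^F$ is nonempty.
The join is therefore $(k-1)$-connected.
Since $j\le k$, any map to it from $\partial D^j$ extends over $D^j$.
\end{proof}

To verify condition (1), we use the equivariant form of the Andreotti--Frankel theorem.

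\begin{lem}
\label{lem_affine}
Let a compact Lie group $K$ act unitarily on $\CC^N$, and let $X\subset\CC^N$ be an invariant smooth closed subvariety of complex dimension $d$.
Then $X$ is $K$-homotopy equivalent to a finite $K$-CW complex of dimension at most $d$.
\end{lem}

\begin{proof}
The function $|z|^2$ on $X$ is invariant, proper and strictly plurisubharmonic.
It has finitely many critical values since it is semialgebraic.
By \cite{Was69}, a $C^2$-small invariant perturbation with compact support turns it into a function with finitely many critical orbits, all nondegenerate.
Moreover, up to $K$-homotopy, $X$ is obtained by attaching one disk bundle $K\times_{K_x}D^\lambda$ for each critical orbit $Kx$ of index $\lambda$.

The perturbed function is still strictly plurisubharmonic.
So its Hessian $q$ at a critical point $x$ satisfies $q(v)+q(iv)>0$ for $v\ne0$.
A real subspace on which $q\le0$ thus contains no complex line, and has dimension at most $d$.
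Applying this to the sum of the tangent space of the orbit and the negative subspace, we get $\dim Kx+\lambda\le d$.
The lemma follows by triangulating the disk bundles equivariantly \cite{Ill83}.
\end{proof}

\section{Braid groups and hyperplane arrangements}
\label{section_plane}

Let $\mathcal{A}$ be a finite set of linear hyperplanes in $V=\CC^d$ whose intersection is $0$, and let $Y$ be the complement of their union.
We write
\[
(V,\mathcal{A})=(V_1,\mathcal{A}_1)\times\cdots\times(V_c,\mathcal{A}_c)
\]
for the decomposition into irreducible arrangements, and $Y=Y_1\times\cdots\times Y_c$ accordingly.
Let $W\subset\operatorname{GL}(V)$ be a finite group generated by complex reflections.
We assume that $W$ preserves $\mathcal{A}$ and that all its reflecting hyperplanes belong to $\mathcal{A}$.
The trivial group is allowed.
By Steinberg's theorem, the stabilizer in $W$ of a vector is generated by reflections (see \cite{LT09}), so $W$ acts freely on $Y$.

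\begin{thm}
\label{thm_arrangement}
If $Y$ is aspherical, then $\TC_r(Y/W)=rd-c$.
\end{thm}

We first note that $W$ is a product $W_1\times\cdots\times W_c$ of reflection groups $W_i\subset\operatorname{GL}(V_i)$.
Indeed, let $s\in W$ be a reflection in the hyperplane $\ker\alpha$ with $\alpha\in V_i^\ast$, and let $\beta\in V_j^\ast$ define a hyperplane of $\mathcal{A}$, where $j\ne i$.
Then $s\beta$ lies in $\beta+\CC\alpha$ and in one of the summands of $V^\ast$, which forces $s\beta=\beta$.
So $s$ fixes $V_j^\ast$ for $j\ne i$, and it preserves $V_i^\ast$.

The proof of the theorem needs two lemmas, one for the abelian subgroup and one for the coefficients.

\begin{lem}
\label{lem_retract}
The space $Y$ retracts onto a compact torus of dimension $d$.
In particular, $H^d(Y;\CC)\ne0$, and $\pi_1(Y)$ has a subgroup $A_0\cong\ZZ^d$ which injects into $H_1(Y;\ZZ)$.
\end{lem}

\begin{proof}
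Choose coordinates $z_1,\ldots,z_d$ among the defining forms of $\mathcal{A}$, so that $Y\subset(\CC^\times)^d$.
Consider the torus given by $|z_j|=\varepsilon^j$ for $1\le j\le d$.
If $\varepsilon$ is small, then on this torus the first nonzero term of each defining form has larger absolute value than the sum of its other terms.
So the torus lies in $Y$.
It is a retract of $(\CC^\times)^d$ and hence of $Y$.
\end{proof}

The group $H_1(Y;\ZZ)$ is free abelian on the meridians $e_H$ of the hyperplanes $H\in\mathcal{A}$, and $W$ permutes them.
Let $Z\subset H_1(Y;\ZZ)$ be the subgroup generated by the $c$ elements $\sum_{H\in\mathcal{A}_i}e_H$.
It is $W$-invariant, and the quotient is free abelian.
So we can choose a character
\[
\xi\colon H_1(Y;\ZZ)\to\CC^\times
\quad\text{with}\quad
\ker\xi=Z.
\]
Let $L$ be the corresponding local system of rank one.

\begin{lem}
\label{lem_generic}
We have $H^d(Y;L)\ne0$.
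\end{lem}

\begin{proof}
By the K\"unneth formula, we may assume that $\mathcal{A}$ is irreducible.
Then $Y\cong\CC^\times\times U$, where $U\subset\CC P^{d-1}$ is the complement of the projectivized arrangement.
The class of the factor $\CC^\times$ is $\sum_He_H$, so $L$ is pulled back from $U$.
It remains to show $H^{d-1}(U;L)\ne0$, which is clear for $d=1$.

For $d\ge2$, we use the standard nonresonance theorem (see \cite{CDO03}).
It says that $H^j(U;L)=0$ for $j\ne d-1$, provided that $\prod_{H\supset I}\xi(e_H)\ne1$ for every nonempty intersection $I$ of one or more of the projective hyperplanes.
The hyperplanes containing such an $I$ form a nonempty proper subset of $\mathcal{A}$.
So $\sum_{H\supset I}e_H$ is not in $Z$, and the condition holds.
Therefore
\[
\dim H^{d-1}(U;L)=|\chi(U)|.
\]
The right side is the beta invariant of the matroid of $\mathcal{A}$.
By Crapo's theorem \cite{Cra67}, it is positive when $\mathcal{A}$ is irreducible.
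\end{proof}

For the braid arrangement on $n$ strands, the last number is $(n-2)!$.

\begin{proof}[Proof of Theorem \ref{thm_arrangement}]
Put $X=Y/W$, $G=\pi_1(X)$ and $P=\pi_1(Y)$.
The subgroup $P$ is normal in $G$, and conjugation acts on $H_1(P;\ZZ)$ through $G/P\cong W$.

We begin with the lower bound.
The kernel of $\xi$ on $A_0$ has rank at most $c$.
So there is a subgroup $A\subset A_0$ of rank $d-c$ on which $\xi$ is injective.
Since $Z$ is $W$-invariant, we have
\[
\xi(xgx^{-1})\ne1
\quad\text{for all $g\in A\setminus\{1\}$ and $x\in G$}.
\]
Let $\Gamma=P^{r-1}$ act on $M=\CC$ by applying $\xi$ to the first coordinate.
Then condition (1) of Theorem \ref{thm_lower} holds.
Since $Y$ is aspherical, $H^{(r-1)d}(\Gamma;M)$ contains
\[
H^d(Y;L)\otimes H^d(Y;\CC)^{\otimes(r-2)},
\]
which is nonzero by Lemmas \ref{lem_retract} and \ref{lem_generic}.
Hence $\TC_r(X)\ge(d-c)+(r-1)d=rd-c$.

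For the upper bound, let $T=(S^1)^c$ act on $V$ by scalars on each $V_i$.
This action commutes with $W$ and is free on $Y$, so it descends to an action on $X$ with finite stabilizers.
By the Chevalley--Shephard--Todd theorem (see \cite{LT09}), homogeneous basic invariants of the groups $W_i$ identify $V/W$ with $\CC^d$.
In these coordinates, $T$ acts linearly and diagonally.
The product of the defining forms of $\mathcal{A}$, raised to the power $|W|$, is $W$-invariant.
It gives a polynomial $\delta$ on $\CC^d$, which is an eigenfunction of $T$, such that
\[
X=\{y\in\CC^d\mid\delta(y)\ne0\}.
\]
The map $y\mapsto(y,\delta(y)^{-1})$ embeds $X$ equivariantly as a closed subvariety of a unitary representation.
So condition (1) of Proposition \ref{prp_upper} holds by Lemma \ref{lem_affine}.
For a subgroup $F\subset T$, the set $X^F$ is Zariski open in the complex vector space $(\CC^d)^F$.
It is therefore empty or path-connected.
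Proposition \ref{prp_upper} now gives $\TC_r(X)\le rd-c$.
\end{proof}

The space $\UConf_n(\CC)$ deformation retracts onto the configurations with barycenter $0$.
These form the space $Y/W$ for the braid arrangement and the symmetric group, where $d=n-1$ and $c=1$.
We thus obtain the conjecture of Bianchi and Recio-Mitter.

\begin{cor}
\label{cor_plane}
For $n\ge2$, we have $\TC_r(\UConf_n(\CC))=r(n-1)-1$.
In particular, the braid group on $n$ strands has topological complexity $2n-3$.
\end{cor}

The complement of the reflection arrangement of a finite reflection group is aspherical, by Deligne \cite{Del72} in the real case and by Bessis \cite{Bes15} in general.
This gives the following.

\begin{cor}
Let $W$ be a finite complex reflection group of rank $d$ with $c$ irreducible factors.
Then the braid group $G$ of $W$ satisfies $\TC_r(G)=rd-c$.
This applies in particular to every Artin group of finite type.
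\end{cor}

\begin{rem}
We may also take the braid arrangement with a Young subgroup $W$.
So the value $r(n-1)-1$ is unchanged if the $n$ robots are divided into several types in any way, and only robots of the same type are interchangeable.
\end{rem}

\section{Braid groups of closed surfaces}
\label{section_closed}

Let $\Sigma$ be a closed connected aspherical surface and $n\ge2$.
Put
\[
G=\pi_1(\UConf_n(\Sigma)),
\quad
P=\pi_1(\Conf_n(\Sigma)),
\quad
\pi=\pi_1(\Sigma).
\]
Recording the first point gives the Fadell--Neuwirth exact sequence \cite{FN62}
\[
1\to K\to P\to\pi\to1,
\qquad
K=\pi_1(\Conf_{n-1}(\Sigma\setminus\{\text{point}\})).
\]
We write $\bar g\in\pi$ for the image of $g\in P$.
The group $K$ is an iterated extension of $n-1$ finitely generated nonabelian free groups.
So it has a finite classifying space, $\cd K\le n-1$, and $\cd P\le n+1$.
The group $G$ is torsion-free and contains $P$ with finite index, so $\cd G\le n+1$ as well.

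\begin{lem}
\label{lem_K}
We have $b^{(2)}_{n-1}(K)\ne0$.
\end{lem}

\begin{proof}
We use the following part of \cite[Theorem 7.2]{Luc02}.
Let $N$ be a normal subgroup of a group $\Gamma$ such that $\Gamma/N$ has an element of infinite order.
If $b^{(2)}_i(N)=0$ for $i<j$ and $b^{(2)}_j(N)<\infty$, then $b^{(2)}_i(\Gamma)=0$ for $i\le j$.
For a punctured surface $S$ with $\chi(S)<0$, apply this inductively to the extensions
\[
1\to\pi_1(\Conf_j(S\setminus\{\text{point}\}))\to\pi_1(\Conf_{j+1}(S))\to\pi_1(S)\to1.
\]
We get $b^{(2)}_i(K)=0$ for $i<n-1$.
Hence $b^{(2)}_{n-1}(K)=|\chi(K)|$, which is nonzero by multiplicativity of the Euler characteristic.
\end{proof}

Next we define a subgroup of braids in which all the points move as a small cluster.
Fix a Riemannian metric and numbers $0<\varepsilon_2<\cdots<\varepsilon_n<\varepsilon$ below its injectivity radius.
Let $\Sigma^+$ be $\Sigma$ if it is orientable, and its orientation cover otherwise.
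Let $N$ be the space of tuples $(p;u_2,\ldots,u_n)$, where $p\in\Sigma^+$ and the $u_j$ are unit tangent vectors at $p$.
This is a principal $(S^1)^{n-1}$-bundle over $\Sigma^+$, and hence a closed orientable aspherical manifold of dimension $n+1$.
Its fundamental group $A$ is a central extension
\[
1\to\Lambda\to A\to\pi_1(\Sigma^+)\to1,
\qquad
\Lambda=\ZZ^{n-1}.
\]
We map $N$ to $\Conf_n(\Sigma)$ by projecting the tuple
\[
(p,\exp_p(\varepsilon_2u_2),\ldots,\exp_p(\varepsilon_nu_n))
\]
to $\Sigma$, and we choose the base configuration $(p_1,\ldots,p_n)$ in the image.

\begin{lem}
\label{lem_cluster}
The homomorphism $A\to P$ is injective, and every conjugate of $\Lambda$ in $G$ is contained in $K$.
\end{lem}

\begin{proof}
Let $(m_2,\ldots,m_n)\in\Lambda$ be nonzero, and let $m_j$ be its first nonzero entry.
After forgetting the points beyond the $j$-th, we see $p_j$ running $m_j$ times around a circle which encloses the stationary points $p_1,\ldots,p_{j-1}$.
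This is a nontrivial element of $\pi_1(\Sigma\setminus\{p_1,\ldots,p_{j-1}\})$, which embeds in $\pi_1(\Conf_j(\Sigma))$.
So $\Lambda$ injects into $K$.
Since $A/\Lambda$ injects into $\pi$, the first assertion follows.

Every strand of an element of $\Lambda$ is a null-homotopic loop in $\Sigma$.
This property is invariant under conjugation in $G$, which proves the second assertion.
\end{proof}

From now on we regard $A$ as a subgroup of $P$.

\begin{thm}
\label{thm_torus}
If $\Sigma$ is the torus and $n\ge2$, then $\TC_r(\UConf_n(\Sigma))=r(n+1)-2$.
\end{thm}

\begin{proof}
Translation gives $P=\ZZ^2\times K$.
Let $\Gamma=P^{r-1}$ act on $M=M_{K^{r-1}}$ through the projection to $K^{r-1}$.
By Lemmas \ref{lem_l2} and \ref{lem_K} and the K\"unneth formula, we have $H^{(r-1)(n+1)}(\Gamma;M)\ne0$.
By Lemmas \ref{lem_l2} and \ref{lem_cluster}, the free abelian group $\Lambda$ satisfies condition (1) of Theorem \ref{thm_lower}.
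Hence
\[
\TC_r(G)\ge(n-1)+(r-1)(n+1)=r(n+1)-2.
\]

For the upper bound, regard $\Sigma$ as an elliptic curve, acting on $X=\UConf_n(\Sigma)$ by translation.
The stabilizers are finite.
For a finite subgroup $F\subset\Sigma$, the fixed set $X^F$ is empty unless $|F|$ divides $n$, in which case it is the connected space $\UConf_{n/|F|}(\Sigma/F)$.

Let $X_0\subset X$ consist of the configurations whose points have sum $0$.
Then $X=\Sigma\times_{\Sigma[n]}X_0$, where $\Sigma[n]$ is the $n$-torsion subgroup.
By Abel's theorem, $X_0$ is the set of reduced divisors in a complete linear system of degree $n$.
It is thus the complement of a hypersurface in $\CC P^{n-1}$, and so a smooth affine variety.
The finite group $\Sigma[n]$ acts on it algebraically, so it embeds equivariantly as a closed subvariety of a unitary representation.
By Lemma \ref{lem_affine}, $X_0$ has a finite equivariant CW model of dimension at most $n-1$.
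Then $X$ has one of dimension at most $n+1$, and Proposition \ref{prp_upper} applies with $d=n+1$ and $c=2$.
\end{proof}

In the rest of the proofs, we assume $\chi(\Sigma)<0$.
Recall that the centralizer in $\pi$ of a nontrivial element $\lambda$ is infinite cyclic.
It is also the centralizer of each nontrivial power of $\lambda$, and the commensurator of $\langle\lambda\rangle$.

We will use the whole group $A$ in place of an abelian subgroup.
Lemma \ref{lem_center} then no longer applies to every stabilizer, but the next lemma shows that the exceptions are cyclic.
Let $\tau=(1,\ldots,1)\in\Lambda$ be the full twist of the cluster.

\begin{lem}
\label{lem_cyclic}
Let $C$ be the centralizer in $A$ of a subset $S\subset G$.
If the image of $C$ in $\pi$ is not cyclic, then $\tau\in C$.
\end{lem}

\begin{proof}
Put $\mathbf{p}=\{p_1,\ldots,p_n\}$.
Since the identity component of $\operatorname{Diff}(\Sigma)$ is contractible \cite{Gra73}, point pushing embeds $G$ in the mapping class group of $(\Sigma,\mathbf{p})$ \cite{Bir69}.
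Let $\Delta$ be the disk of radius $\varepsilon$ about $p_1$, and put $c=\partial\Delta$.
Then $\tau$ is a Dehn twist about $c$.
Moving this disk along with its center, we see that every element of $A$ preserves the isotopy class of $c$ in $\Sigma\setminus\mathbf{p}$.

Fix $s\in S$.
We claim that $s$ also preserves the class of $c$.
Suppose not, and let $c'$ represent $s(c)$ in minimal position with $c$.
The curve $c'$ also bounds a disk $\Delta'$ containing $\mathbf{p}$.
No disk in $\Sigma$ contains $c\cup c'$ in its interior.
Indeed, such a disk would contain $\Delta$ and $\Delta'$, and both curves would be isotopic to its boundary in $\Sigma\setminus\mathbf{p}$.
In particular, $c$ and $c'$ intersect, since otherwise $\Delta$ and $\Delta'$ would be nested.

The connected graph $c\cup c'$ contains a loop which is essential in $\Sigma$.
Otherwise, every boundary circle of a regular neighborhood $R$ of the graph would bound a disk.
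None of these disks contains $R$, so $\Sigma$ would be the union of $R$ and these disks, and would be simply connected.
Basing an essential loop at a vertex of the graph, we get a nontrivial element $\lambda\in\pi$.
Here and below, basepoints in $\Delta$ are identified by paths in $\Delta$.

Let $g\in C$.
Since $g$ commutes with $s$, it preserves the classes of both $c$ and $c'$.
It therefore has a representative $f$ preserving both curves; see \cite[Lemma 2.9]{FM12}, whose proof by the bigon criterion applies equally to two-sided curves in a non-orientable surface.
Some positive power of $f$ preserves every vertex and every oriented edge of the graph.
As $f$ preserves $\Delta$, this power fixes $\lambda$.
But $f$ acts on $\pi$ as conjugation by $\bar g^{\pm1}$.
So a positive power of $\bar g$ commutes with $\lambda$, and hence so does $\bar g$.
Thus the image of $C$ is cyclic, a contradiction.
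This proves the claim.

Now represent $s$ by a diffeomorphism $f$ with $f(\Delta)=\Delta$, and choose an isotopy of $\Sigma$ from the identity to $f$.
Let $\mu\in\pi$ be the loop traced by $\Delta$.
Then $f$ acts on $\pi$ as conjugation by $\mu^{\pm1}$.
Since $s$ commutes with $C$ and $\pi$ has trivial center, $\mu$ centralizes the image of $C$.
This image is not cyclic, so $\mu=1$.
Hence $f$ preserves the orientation of $\Delta$, and $s$ commutes with the Dehn twist $\tau$.
As $s\in S$ was arbitrary, $\tau\in C$.
\end{proof}

The cyclic stabilizers will be grouped by commensurability, as in \cite{LW12}, and then discarded for dimensional reasons.
The latter idea is due to Dranishnikov \cite{Dra20}, who used it for hyperbolic groups.

\begin{thm}
\label{thm_hyperbolic}
If $\Sigma$ is a closed connected surface with $\chi(\Sigma)<0$ and $n\ge2$, then
\[
\TC_r(\UConf_n(\Sigma))=r(n+1).
\]
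\end{thm}

\begin{proof}
Put $m=r(n+1)$.
Since $\cd G\le n+1$ and $n+1\ge3$, the Eilenberg--Ganea theorem gives a classifying space of dimension at most $n+1$.
So $\TC_r(G)\le m$.
For the reverse inequality, we apply Theorem \ref{thm_criterion} to $D=A\times\Gamma$ with $\Gamma=P^{r-1}$.

We first construct the coefficients.
The $\pi^{r-1}$-module
\[
Q=H^{(r-1)(n-1)}(K^{r-1};M_\Gamma)
\]
is nonzero by Lemmas \ref{lem_l2} and \ref{lem_K}.
Let $Q^\ast$ be its algebraic dual and $\CC_w$ the orientation module of the closed manifold $\Sigma^{r-1}$.
Regard these as $\Gamma$-modules, and let $D$ act through $\Gamma$ on
\[
M=M_\Gamma\otimes Q^\ast\otimes\CC_w.
\]
The group $K^{r-1}$ has a finite classifying space and acts trivially on the last two factors.
So the top corner of the Hochschild--Serre spectral sequence and Poincar\'e duality give
\[
H^{(r-1)(n+1)}(\Gamma;M)
\cong H^{2(r-1)}(\pi^{r-1};Q\otimes Q^\ast\otimes\CC_w)
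\cong H_0(\pi^{r-1};Q\otimes Q^\ast).
\]
Evaluation maps the last group onto $\CC$.
Since $H^{n+1}(A;\CC)=\CC$, we conclude that $H^m(D;M)\ne0$.

It remains to prove $H^m_D(E^{\sing};M)=0$.
The subgroup $P$ is normal in $G$ and contains $A$.
So by (\ref{eq_stabilizer}), the first projection identifies $D_\sigma$ with the centralizer $C_\sigma$ of $S_\sigma$ in $A$.
Let $E'\subset E^{\sing}$ be the $D$-subcomplex formed by the cells with $C_\sigma\cap\Lambda\ne1$.
For such a cell, choose $z_\sigma\in D_\sigma$ corresponding to a nontrivial element of $\Lambda$.
It is central in $D_\sigma$ because $\Lambda$ is central in $A$.
By Lemma \ref{lem_cluster}, its image in $\Gamma$ is an element of infinite order of $K^{r-1}$.
Hence $z_\sigma-1$ acts bijectively on $M$, and every subgroup of $D_\sigma$ containing $z_\sigma$ is $M$-acyclic.
In particular,
\begin{equation}
\label{eq_relative}
H^\ast_D(E^{\sing};M)\cong H^\ast_D(E^{\sing},E';M).
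\end{equation}

Let $\sigma$ be a cell of $E^{\sing}$ not in $E'$.
Then $C_\sigma$ embeds in $\pi$ and does not contain $\tau$.
So $D_\sigma$ is infinite cyclic by Lemma \ref{lem_cyclic}.
Let $\mathcal{C}$ be the set of commensurability classes of these cyclic subgroups of $D$.
For $\kappa\in\mathcal{C}$, represented by such a stabilizer $\langle h\rangle$, let $D_\kappa$ be its commensurator in $D$ and put
\[
E_\kappa=\bigcup_{j\ge1}E^{\langle h^{j!}\rangle}\subset E^{\sing}.
\]
This subcomplex depends only on $\kappa$ and is $D_\kappa$-invariant.
It is contractible, being an increasing union of contractible subcomplexes.
Each cell of $E^{\sing}$ outside $E'$ belongs to exactly one $E_\kappa$.
So the cellular chain complex of $(E^{\sing},E')$ is the direct sum of those of the pairs $(E_\kappa,E_\kappa\cap E')$.
Shapiro's lemma gives
\begin{equation}
\label{eq_product}
H^\ast_D(E^{\sing},E';M)\cong\prod_{\kappa\in\mathcal{C}/D}H^\ast_{D_\kappa}(E_\kappa,E_\kappa\cap E';M).
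\end{equation}

If $\sigma$ is a cell of $E_\kappa\cap E'$, then $D_\sigma$ contains a nontrivial power of $h$.
The element $z_\sigma$ commutes with this power, so $z_\sigma\in D_\kappa$.
Thus the stabilizer of $\sigma$ in $D_\kappa$ is $M$-acyclic.
It follows that the factor of (\ref{eq_product}) indexed by $\kappa$ is
\[
H^\ast_{D_\kappa}(E_\kappa;M)=H^\ast(D_\kappa;M).
\]

Finally, $h$ has nontrivial image under $D\to A\to\pi$.
The image of $D_\kappa$ commensurates the cyclic group generated by that element, so it is cyclic.
Hence $D_\kappa\subset A_\kappa\times\Gamma$, where $A_\kappa\subset A$ contains $\Lambda$ with infinite cyclic quotient.
Therefore
\[
\cd D_\kappa\le n+(r-1)(n+1)=m-1.
\]
By (\ref{eq_relative}) and (\ref{eq_product}), we obtain $H^m_D(E^{\sing};M)=0$, as required.
\end{proof}

\begin{rem}
The proof uses only that $G$ is a subgroup of the braid group containing $P$.
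So the same value is obtained for the quotient of $\Conf_n(\Sigma)$ by any subgroup of the symmetric group.
\end{rem}

Neither theorem of this section covers the Klein bottle.
Its fundamental group has noncyclic centralizers, so the proof of Lemma \ref{lem_cyclic} does not apply.
Its circle action has a disconnected fixed set for the subgroup of order two, so Proposition \ref{prp_upper} does not apply either.
In fact, the Klein bottle has topological complexity $4$ \cite{CV17}, which shows that condition (2) of that proposition cannot be dropped.

\begin{problem}
Determine $\TC_r(\UConf_n(\Sigma))$ for the Klein bottle $\Sigma$ and $n\ge2$.
\end{problem}

\end{document}
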